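\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=22mm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}

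\title{Conductors of pairs as integrals of characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conductor of a character of a $p$-adic field is given by an integral which occurs in Weil's explicit formula.
We prove a formula of this kind for the conductor of every pair of generic representations of $\GL_n$ and $\GL_m$, in every residual characteristic.
It is an integral over irreducible polynomials of the product of the germs of the two Harish-Chandra characters.
The same integrand gives the Rankin--Selberg $L$-factor and the logarithmic derivative of the $\gamma$-factor.
We also deduce a formula for conductors on the metaplectic group of rank 1.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection*{Background \& Main results}
Let $F$ be a $p$-adic field with ring of integers $\OO$.
By Casselman \cite{cas1} and Jacquet--Piatetski-Shapiro--Shalika \cite{jpss1}, the conductor of a generic representation of $G_n=\GL_n(F)$ is the first level at which it has a fixed vector.
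For the metaplectic cover of $\SL_2(F)$, Roberts--Schmidt \cite{rs} counted the newforms.
Ishimoto \cite{ish} then computed the conductors for odd $p$, one family of representations at a time, and matched them with the conductors of theta lifts.
Dimensions of spaces of fixed vectors are values of the character, and this theta correspondence is governed by a character identity.
So these results lead to a general question: how does one read a conductor from a character?

For a character $\chi$ of $F^\times$, the answer is Weil's formula \cite{weil}
\[
 a(\chi)=\int_{\OO^\times}\frac{1-\chi(u)}{|1-u|}\,du,\qquad \vol(\OO^\times)=1.
\]
We answer the question for the Rankin--Selberg conductor $a(\pi,\pi')$ of representations of $G_n$ and $G_m$, which is the Artin conductor of the tensor product of their parameters.

Identify a regular semisimple class in $G_n$ with its characteristic polynomial $P$.
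Put $|D(P)|=\prod_{i\ne j}|1-x_i/x_j|$, where the $x_i$ are the roots of $P$.
Let $\Theta_\pi$ be the character of $\pi$, and put $\Phi_\pi=|D|^{1/2}\Theta_\pi$.
Let $\EE_k$ be the set of monic irreducible $P\in F[X]$ of degree $k$ with $P(0)\neq0$, and $\EE_k^j$ the subset where $P(0)$ has valuation $j$.
Let $\DD_k$ be a central division algebra over $F$ of dimension $k^2$.
We normalize a measure $dP$ on $\EE_k$ so that $|D(P)|\,dP$ is the image, under the reduced characteristic polynomial, of the Haar measure on $\DD_k^\times$ with $\vol(\OO_{\DD_k}^\times)=1$.
For $P\in\EE_k$ with $k\le n$ and $P\ne X-1$, the \emph{germ} of $\pi$ at $P$ is
\begin{equation}\label{germ}
 c_\pi(P)=\frac1{(n-k)!}\lim_{t_i\to1}\Phi_\pi\bigl(P(X)(X-t_1)\cdots(X-t_{n-k})\bigr),
\end{equation}
where the $t_i\in F^\times$ are distinct.
We put $c_\pi(P)=0$ if $k>n$, and write $c_\pi(u)=c_\pi(X-u)$.

Our main result is the following.
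\begin{theorem}\label{main}
Let $\pi$ and $\pi'$ be irreducible generic representations of $G_n$ and $G_m$. Then
\[
 a(\pi,\pi')=\int_{\OO^\times}\frac{nm-c_\pi(u)c_{\pi'}(u)}{|1-u|}\,du-\sum_{k=2}^{\min(n,m)}\int_{\EE_k^0}\frac{c_\pi(P)c_{\pi'}(P)}{|P(1)|}\,dP,
\]
and all the integrals converge absolutely.
\end{theorem}
The polynomials whose roots are not units account for the $L$-factors.
This gives the whole local term of the explicit formula for a Rankin--Selberg $L$-function.
\begin{theorem}\label{gamma}
For $\pi,\pi'$ as above, we have an identity of power series in $q^{-s}$
\[
 \log L(s,\pi,\pi')=\sum_{j\ge1}\frac{q^{-js}}{j}\sum_{k\ge1}\int_{\EE_k^j}c_\pi(P)c_{\pi'}(P)\,dP.
\]
If $\pi$ and $\pi'$ are tempered and $\operatorname{Re}s=1/2$, then
\[
 \frac1{\log q}\,\frac{\gamma'}{\gamma}(s,\pi,\pi')=\sum_{k\ge1}\operatorname{p.v.}\int_{\EE_k}c_\pi(P)c_{\pi'}(P)\frac{|P(0)|^s}{|P(1)|}\,dP.
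\]
Here $\operatorname{p.v.}$ means that $c_\pi c_{\pi'}$ is replaced by $c_\pi c_{\pi'}-nm$ on $\EE_1^0=\OO^\times$.
\end{theorem}
Theorem \ref{main} also identifies the part of the character that is seen by twisted conductors.
\begin{corollary}\label{cor}
Let $\pi,\pi'$ be irreducible generic representations of $G_n$.
\begin{enumerate}
\item[(1)] Let $m\le n$. We have $a(\pi,\tau)=a(\pi',\tau)$ for all irreducible generic $\tau$ of $G_1,\dots,G_m$ if and only if $c_\pi=c_{\pi'}$ on $\EE_1^0,\dots,\EE_m^0$.
\item[(2)] If $\pi,\pi'$ are discrete series, and $\xi,\xi'$ are the characters of the corresponding representations of $\DD_n^\times$, then
\[
 2a(\pi,\pi'^\vee)-a(\pi,\pi^\vee)-a(\pi',\pi'^\vee)\ \ge\ \int_{\OO_{\DD_n}^\times}\frac{|\xi(x)-\xi'(x)|^2}{|\operatorname{Nrd}(1-x)|}\,dx.
\]
Equality holds if and only if the conditions in (1) hold for $m=n-1$.
\end{enumerate}
\end{corollary}
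In \S\ref{secmp} we transfer Theorem \ref{main} to the metaplectic group of rank 1.
We do not obtain a formula in terms of genuine characters in higher rank.

The closest earlier result is Waldspurger's integral formula \cite{wal} for the root number $\varepsilon(1/2,\pi,\pi')$ of two self-dual tempered representations with $n-m$ odd.
Its conjugate self-dual version is due to Beuzart-Plessis \cite{bp}.
Those formulae use germs of twisted characters.
Theorem \ref{main} concerns the other ingredient of the $\varepsilon$-factor, its exponent.
It uses ordinary characters and needs no self-duality.
Bushnell--Henniart--Kutzko \cite{bhk} computed $a(\pi,\pi')$ in a different way, from simple types; for inequalities between these conductors see \cite{bh,lap}.
The case $(n,m)=(2,1)$ of Theorem \ref{main} is implicit in the classical computation of characters in the Kirillov model \cite[\S7]{jl}.

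Here is the idea of the proof.
In each variable, both sides of Theorem \ref{main} are derivations of a ring of characters restricted to compact elements.
This ring is generated by the trivial representations and by virtual characters which vanish near $\det(1-g)=0$.
The former are treated by direct calculation.
For the latter, we compute in two ways the trace of a discrete series matrix coefficient on a growing space of fixed vectors.
The use of two cut-offs in this trace follows Connes' local trace formula for $\GL_1$ \cite{con}; see also \cite{bur}.
The germs, and the device of determining the singular terms by induced representations, are modelled on the work of Waldspurger and Beuzart-Plessis.

\subsection*{Organization}
The ring of characters is studied in \S\ref{secring}.
In \S\ref{sectrace} we introduce the spaces of fixed vectors and compute the trace.
The results stated above are proved in \S\ref{secproof}, and \S\ref{secmp} treats the metaplectic group.

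\subsection*{Convention \& Notation}
The field $F$ is any finite extension of $\mathbb{Q}_p$.
We write $\pp=\varpi\OO$ for the maximal ideal, $v$ for the valuation, and $q=|\varpi|^{-1}=\#\OO/\pp$.
The additive character $\psi$ is trivial on $\OO$ but not on $\pp^{-1}$.
Local factors are those of \cite{jpss2} with respect to $\psi$, so that
\[
 \varepsilon(s,\pi,\pi')=\varepsilon(1/2,\pi,\pi')\,q^{a(\pi,\pi')(1/2-s)}.
\]
Let $K_n=\GL_n(\OO)$, with principal congruence subgroups $K_n(l)$.
Let $U_n$ be the group of upper unitriangular matrices, with its standard character $\psi$, and let $w_n$ be the antidiagonal permutation matrix.
Put $\nu=|\det|$ and $G_n^j=\{g\mid v(\det g)=j\}$.
We write $P_g$ for the characteristic polynomial of $g$, and $\|g\|$ for the largest absolute value of an entry of $g$ or $g^{-1}$.

Normalized parabolic induction is denoted by $\times$.
Discrete series are unitary.
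They are the generalized Steinberg representations $\St_l(\rho)$, and we put $\St_l=\St_l(1)$.
Every irreducible generic representation is a product $\delta_1\nu^{s_1}\times\dots\times\delta_r\nu^{s_r}$ with discrete series $\delta_i$ \cite{zel}.
Both $a(\pi,\pi')$ and $\log L(s,\pi,\pi')$ are additive in these factors \cite{jpss2}.
A \emph{tempered family} is the compact torus obtained by fixing the $\delta_i$ and letting the $\nu^{s_i}$ run over unitary characters.
We write $\delta\sim\delta'$ if $\delta'$ is an unramified twist of $\delta$.
By the Jacquet--Langlands correspondence \cite{dkv} and Schur orthogonality on $\DD_k^\times$, discrete series of $G_k$ satisfy
\begin{equation}\label{orth}
 \int_{\EE_k^j}\Phi_\delta\Phi_{\delta'}\,dP=\sum_{z:\ \delta'\cong\delta^\vee\otimes z^{v\circ\det}}z^j.
\end{equation}

\section{Characters on compact elements}\label{secring}
In this section we interpret both sides of Theorem \ref{main} as bilinear forms on a ring, and find generators of the ring.

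\subsection{The ring $Q$}
For functions on monic separable polynomials of degrees $n_1$ and $n_2$, put
\[
 (\Phi*\Psi)(P)=\sum_{P=P_1P_2,\ \deg P_i=n_i}\Phi(P_1)\Psi(P_2).
\]
Van Dijk's formula \cite{vd} says that $\Phi_{\pi\times\pi'}=\Phi_\pi*\Phi_{\pi'}$.

Let $\PP_n$ be the compact space of monic $P\in\OO[X]$ of degree $n$ with $P(0)\in\OO^\times$.
These are the characteristic polynomials of the compact elements of $G_n$.
On the separable elements of $\PP_n$, put $\one_n=|D|^{1/2}$; this is the normalized character of the trivial representation.
Let $Q=\bigoplus_{n\ge0}Q_n$ be the graded $\C$-algebra generated under $*$ by the functions $\varphi\one_n$, where $\varphi$ is locally constant on $\PP_n$.
Put $I_n=\sum_{0<k<n}Q_k*Q_{n-k}$.
Let $Q_n^\circ$ be the space of $\Phi\in Q_n$ which vanish on $\{|P(1)|<\eta\}$ for some $\eta>0$.

\begin{lemma}\label{lemring}
\begin{enumerate}
\item[(1)] For every irreducible representation $\pi$ of $G_n$, the restriction of $\Phi_\pi$ to $\PP_n$ lies in $Q_n$.
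\item[(2)] $Q_n=I_n+Q_n^\circ+\C\one_n$ for $n\ge1$.
\item[(3)] $Q$ is the polynomial ring on the $\Phi_\delta$, where $\delta$ runs over the discrete series of all $G_n$ modulo $\sim$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\varphi$ is locally constant, then $\varphi(P_1P_2)$ is a finite sum of products $\varphi_1(P_1)\varphi_2(P_2)$ of locally constant functions.
Hence $Q_n$ and $I_n$ are stable under multiplication by $\varphi$.
So membership in either space can be checked locally on $\PP_n$.

Let $y$ be a compact semisimple element, with centralizer $\prod_i\GL_{r_i}(E_i)$.
Near $y$, the character $\Theta_\pi$ is a combination of Fourier transforms of nilpotent orbital integrals on the Lie algebra of the centralizer \cite{hc}.
Up to scalars, these are the germs of the characters induced from trivial representations of its Levi subgroups \cite{howe}.
Apply van Dijk's formula over the fields $E_i$.
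By Hensel's lemma, the factorizations occurring there correspond to factorizations over $F$ of polynomials near $P_y$, and the discriminants differ by constants.
Thus, near $P_y$, the function $\Phi_\pi$ is a combination of products $\varphi_1\one_{n_1}*\dots*\varphi_r\one_{n_r}$.
This proves (1).

We claim that any $\Phi\in Q_n$ which vanishes on $\EE_n^0$ lies in $I_n$.
Since $I_n$ vanishes on $\EE_n^0$, we may assume that $\Phi=\varphi\one_n$.
We argue near a point $P_0\in\PP_n$.
If $P_0$ is a power of an irreducible polynomial, then it lies in the closure of $\EE_n^0$, so $\varphi$ vanishes near $P_0$.
Otherwise $P_0=P_1P_2$ with coprime nonconstant factors.
By Hensel's lemma, $\one_n$ then agrees near $P_0$ with a multiple of $\varphi_1\one_{n_1}*\varphi_2\one_{n_2}$, where $\varphi_i$ is the characteristic function of a small neighbourhood of $P_i$.
The claim follows.

An irreducible $P$ with $|P(1)|$ small is close to $(X-1)^n$.
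Hence $(\varphi-\varphi((X-1)^n))\one_n$ agrees on $\EE_n^0$ with an element of $Q_n^\circ$, and the claim gives (2).

The pullback of $\varphi$ to $\OO_{\DD_n}^\times$ is the restriction of a locally constant class function on the compact group $\DD_n^\times/\varpi^\Z$.
By \cite{dkv}, $\varphi\one_n$ therefore agrees on $\EE_n^0$ with a finite combination of the $\Phi_\delta$.
By the claim and induction, the $\Phi_\delta$ generate $Q$.
Their monomials are the restricted characters of the distinct tempered families.
These are linearly independent, since the $K_n$-types of Schneider--Zink \cite[\S6]{sz} have a unitriangular multiplicity matrix with respect to the tempered families.
\end{proof}

\subsection{Two bilinear forms}
For $\Phi\in Q_n$, define $c_\Phi(P)$ by \eqref{germ}, and define $c_0(\Phi)$ by the same limit with $P=1$ and $k=0$.
For a generator $\Phi=\varphi\one_n$ the limits exist.
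Namely, $c_0(\Phi)$ is $\varphi(X-1)$ if $n=1$ and $0$ if $n\ge2$, and
\begin{equation}\label{gen}
 c_\Phi(P)=\begin{cases}\varphi(P)\,\one_n(P),&\deg P=n,\\ \varphi((X-1)P)\,|P(1)|\,\one_{n-1}(P),&\deg P=n-1,\\0,&\text{otherwise.}\end{cases}
\end{equation}
By the definition of $*$, the limits exist on all of $Q$, and $c_0$ is a ring homomorphism.
Moreover, for irreducible $P$, the linear form $\partial(\Phi)=c_\Phi(P)$ is a \emph{derivation}, in the sense that
\[
 \partial(\Phi*\Psi)=\partial(\Phi)c_0(\Psi)+c_0(\Phi)\partial(\Psi).
\]
By Rodier's theorem on the regular nilpotent coefficient \cite{rod}, $c_0(\Phi_\pi)=1$ for generic $\pi$.
For $\Phi\in Q_n$, put $c_\Phi(1)=nc_0(\Phi)$.
Then \eqref{gen} shows that $c_\Phi(u)=c_\Phi(1)+O(|1-u|)$ on $\OO^\times$, and that $c_\Phi=O(|D|^{1/2})$ on each $\EE_k^0$.

The $j$-th unit group of $\DD_k$ has volume $q^{-k(j-1)}/(q^k-1)$ for $j\ge1$.
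Summing a geometric series, we get
\begin{equation}\label{vol}
 \int_{\EE_k^0}|D(P)|\,|P(1)|^s\,dP=1+\frac{q^{-s}-1}{(q^k-1)(1-q^{-s-k})}\qquad(s>-k).
\end{equation}
Hence the following integrals converge absolutely for all $\Phi,\Psi\in Q$:
\[
 B(\Phi,\Psi)=\int_{\OO^\times}\frac{c_\Phi(1)c_\Psi(1)-c_\Phi(u)c_\Psi(u)}{|1-u|}\,du-\sum_{k\ge2}\int_{\EE_k^0}\frac{c_\Phi(P)c_\Psi(P)}{|P(1)|}\,dP.
\]
By Lemma \ref{lemring} (3), there is also a bilinear form $A$ on $Q$ with $A(\Phi_\pi,\Phi_{\pi'})=a(\pi,\pi')$ for all generic $\pi,\pi'$, which vanishes when one argument is in $Q_0$.
Both forms are symmetric, and both are derivations in each variable.
Theorem \ref{main} asserts that $A=B$.

\subsection{Extension by zero}
We recall Casselman's theorem \cite{cas2}.
Suppose that $P=P_1\cdots P_r$, where all roots of $P_i$ have the same valuation, and that these valuations strictly decrease with $i$.
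Then $\Phi_\pi(P)$ is the value at $(P_1,\dots,P_r)$ of the normalized character of the normalized Jacquet module of $\pi$ along the corresponding standard parabolic subgroup.
The next lemma is a form of Clozel's formula for compact traces \cite{clo1}.
\begin{lemma}\label{lemwave}
For $\Phi\in Q_n$, there is a finite complex measure $\mu$ on a finite union of tempered families such that $\int\Phi_\pi\,d\mu(\pi)$ equals $\Phi$ on $\PP_n$ and vanishes outside $\PP_n$.
Moreover,
\[
 \int d\mu=c_0(\Phi),\qquad \int a(\pi,\delta)\,d\mu(\pi)=A(\Phi,\Phi_\delta).
\]
\end{lemma}
\begin{proof}
The last two identities follow from the first assertion, because $\Phi_\pi|_{\PP_n}$ is constant along a tempered family.
By taking products, it is enough to prove the first assertion for $\Phi=\Phi_\delta$.
Let $\Phi_\delta^{[j]}$ be $\Phi_\delta$ on the polynomials all of whose roots have valuation $j/n$, and zero elsewhere.
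We show by induction on $n$ that $\Phi_\delta^{[j]}$ is represented by a measure on a fixed finite union of families, with total variation bounded independently of $j$.

The product of $\Phi_\delta$ with the characteristic function of $G_n^j$ is an integral over the unitary unramified twists of $\delta$, of total variation $1$.
By Casselman's theorem, it is also equal to
\[
 \Phi_\delta^{[j]}+\sum_{r\ge2}\ \sum_{(n_i)}\ \sum_{(j_i)}q^{-\sum s_ij_i}\,\Phi_{\delta_1}^{[j_1]}*\dots*\Phi_{\delta_r}^{[j_r]}.
\]
Here $(n_i)$ runs over the compositions of $n$ for which the Jacquet module is nonzero.
This module is $\bigotimes\delta_i\nu^{s_i}$, with $\delta_i$ discrete, $s_1>\dots>s_r$ and $\sum n_is_i=0$ \cite{zel}.
The integers $j_i$ satisfy $\sum j_i=j$ and $j_1/n_1>\dots>j_r/n_r$.
They are determined by the numbers $y_i=\sum_{k\le i}(j_k-n_kj/n)\in\frac1n\Z_{>0}$ for $i<r$, and
\[
 \sum s_ij_i=\sum_{i<r}(s_i-s_{i+1})y_i.
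\]
So the sum of the coefficients is bounded independently of $j$.
This completes the induction.
\end{proof}

\section{Fixed vectors and a trace formula}\label{sectrace}
In this section we compute $A$ on $Q_n^\circ$.
Let $n>m\ge1$, put $r=n-m-1$, and embed $H=G_m$ in the upper left corner of $G_n$.
Let $M\subset G_n$ be the mirabolic subgroup of matrices with last row $(0,\dots,0,1)$.
Let $U'$ be the unipotent radical of the standard parabolic subgroup of type $(m,1,\dots,1)$.
The representation $\pi$ of $G_n$ ranges over a fixed finite union $\TT$ of tempered families, and it is realized in its $\psi$-Whittaker model.

Let $R$ be the right translation action of $H$ on $\HH=L^2(U_m\backslash H,\psi)$.
For $h\in U_m\diag(a_1,\dots,a_m)K_m$, put $x(h)=v(a_m)$ and $y(h)=v(a_1)$.
A $K_m(l)$-invariant element of $\HH$ is supported where
\begin{equation}\label{dom}
 v(a_i)\ge v(a_{i+1})-l\qquad(1\le i<m).
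\end{equation}

\subsection{The spaces $V_N$}
Let $N\ge1$.
Put $\Lambda=(r+1)N$ and
\[
 (\lambda_1,\dots,\lambda_n)=(\Lambda,\dots,\Lambda,0,2N,\dots,2rN),\qquad d=\diag(\varpi^{\lambda_1},\dots,\varpi^{\lambda_n}).
\]
Let $J=dJ^0d^{-1}$, where $J^0\subset K_n$ is the inverse image of $U'(\OO/\pp^{2N})$.
Explicitly, $g\in J$ if and only if
\[
 v((g-1)_{ik})\ge\begin{cases}\lambda_i-\lambda_k,&k>\max(i,m),\\2N+\lambda_i-\lambda_k,&\text{otherwise.}\end{cases}
\]
The function $\chi(g)=\psi(\sum_{i>m}g_{i,i+1})$ is a character of $J$, and $K_m$ normalizes $(J,\chi)$.
We have $J=(J\cap U')K_m(2N)J^-$, where $J^-$ consists of the lower triangular elements of $J$ with upper left block $1_m$.
Define the finite-dimensional space
\[
 V_N=\{W\in\pi\mid \pi(g)W=\chi(g)W\text{ for all }g\in J\}.
\]
The same definition with $m=0$ gives the Howe vectors.
For a locally integrable function $\Theta$ on $G_n$ and $h\in H$, put
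\[
 \Theta^{(N)}(h)=\vol(J)^{-1}\int_J\Theta(hg)\chi(g)^{-1}\,dg.
\]

For an $r\times m$ matrix $c$, let $\bar n(c)\in M$ be the lower unipotent matrix with $c$ in the rows $m+1,\dots,n-1$ and the first $m$ columns.
The lattice $\LL=\{c\mid\bar n(c)\in J\}$ has rows in $\pp^{(2i-r+1)N}$ for $0\le i<r$, so it has volume $1$.
Put
\[
 \kappa(h)=|\det h|^{r/2}\vol(\LL\cap\LL h^{-1})>0.
\]

Let $w=\diag(1_m,w_{n-m})$.
The explicit description of $J$ shows that $g\mapsto w\,{}^tg^{-1}w$ preserves $J$ and inverts $\chi$.
Hence $W^*(g)=W(w_n\,{}^tg^{-1}w)$ defines a bijection from $V_N$ to the analogous space for $(\pi^\vee,\psi^{-1})$.
For $h\in H$, put
\[
 \alpha W(h)=|\det h|^{-r/2}W(h),\qquad \alpha'W(h)=\alpha W^*(w_m\,{}^th^{-1}).
\]
If $W'$ is in the $\psi^{-1}$-Whittaker model of an irreducible generic representation $\sigma$ of $H$, write
\[
 Z(s,\phi,W')=\int_{U_m\backslash H}\phi(h)W'(h)|\det h|^{s-1/2}\,dh.
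\]

\begin{lemma}\label{lemalpha}
Let $W\in V_N$.
\begin{enumerate}
\item[(1)] The restriction of $W$ to $M$ is supported in $U'H(J^-\cap M)$. The function $\alpha W$ is supported in $\{x\ge-\Lambda\}$, and $\alpha'W$ in $\{y\le\Lambda\}$.
\item[(2)] The maps $\alpha,\alpha'$ embed $V_N$ in $\HH$, and $\|\alpha'W\|=\varrho\|\alpha W\|$ for a constant $\varrho>0$ independent of $W$ and $N$.
If $E_N$ is the orthogonal projection onto $\alpha(V_N)$, then
\[
 \Theta_\pi^{(N)}(h)=\kappa(h)\tr(R(h)E_N).
\]
\item[(3)] $Z(s,\alpha'W,W')=\omega_\sigma(-1)^{n-1}\gamma(s,\pi,\sigma)Z(s,\alpha W,W')$ as rational functions, where $\omega_\sigma$ is the central character.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $m<k<n$, and let $g\in G_k$ satisfy $W(g)\neq0$.
Use the equivariance of $W$ under the $(k+1)$-st column of $J\cap U'$.
It shows that the $i$-th entry of the $k$-th row of $g-1$ has valuation at least $\lambda_{k+1}-\lambda_i=2N+\lambda_k-\lambda_i$.
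Thus the $k$-th row of $g$ is that of an element of $J^-$, and $g\in U_kG_{k-1}(J^-\cap G_k)$.
Descending induction on $k$ gives the first assertion.
For $k=m$, the same argument gives $x(g)\ge-\Lambda$.
Applying this to $W^*$ gives the assertion on $\alpha'W$.

(2) The form $\langle W,W_1\rangle=\int_{U_n\backslash M}W\overline{W_1}$ is a $G_n$-invariant inner product on $\pi$ \cite{ber}.
Almost every element of $M$ is uniquely a product $uh'b$, with $u\in U'$, $h'\in H$, and $b\in M$ lower triangular with upper left block $1_m$.
In these coordinates the measure is $|\det h'|^{-r}dh'\,db$, with $db$ a right Haar measure.
By (1), $W(h'b)$ is $W(h')$ if $b\in J^-$, and is zero otherwise.
Since $\bar n(c)h=h\bar n(ch)$, we obtain
\[
 \langle\pi(h)W,W_1\rangle=\vol(J^-\cap M)\,\kappa(h)\,\langle R(h)\alpha W,\alpha W_1\rangle\qquad(W,W_1\in V_N).
\]
For $h=1$, this says that $\alpha$ is a multiple of an isometry.
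Summing over an orthonormal basis gives the trace identity.
The same formula holds for $W^*$, with the same volume.
Finally, $\|W^*\|/\|W\|$ is constant on $\pi$ by Schur's lemma.

(3) The functional equation \cite[Theorem 2.7]{jpss2} says that the right hand side is equal to
\[
 \int_{U_m\backslash H}\int W^*(h\bar n(c))\,W'(w_m\,{}^th^{-1})\,|\det h|^{1/2-s-r/2}\,dc\,dh.
\]
By (1), the integral of $W^*(h\bar n(c))$ over $c$ is $\vol(\LL)W^*(h)=W^*(h)$.
Now replace $h$ by $w_m\,{}^th^{-1}$.
\end{proof}

\begin{lemma}\label{lemsize}
Fix $l\ge1$. There is a constant $C$ such that the following hold for all $\pi\in\TT$ and $N\ge C$.
\begin{enumerate}
\item[(1)] The space $\alpha(V_N)$ contains every $K_m(l)$-invariant element of $\HH$ supported in $\{x\ge-\Lambda,\ y\le\Lambda-C\}$. The space $\alpha'(V_N)$ contains those supported in $\{x\ge-\Lambda+C,\ y\le\Lambda\}$.
\item[(2)] $\dim V_N^{K_m(l)}\le CN^m$.
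\end{enumerate}
\end{lemma}
\begin{proof}
(1) We first construct $W_1\in\pi$ with two properties.
Its restriction to $M$ is supported on $U_n(M\cap K_n(ml))$, where it is given by $uk\mapsto\psi(u)$.
It is fixed by $K_n(C_1)$, with $C_1$ independent of $\pi\in\TT$.

The Jacquet integral of a section supported in the open cell gives a vector $W_0$ with $W_0(1)=1$, whose level is bounded on $\TT$.
Project it to the space of Howe vectors for a fixed large $N$.
This does not change its value at $1$.
By the proof of Lemma \ref{lemalpha} (1) with $m=0$, the restriction of the result to $M$ is a nonzero element of $\operatorname{c-Ind}_{U_n}^M\psi$ independent of $\pi$.
This representation of $M$ is irreducible, so a fixed combination of $M$-translates gives $W_1$.

Now let $h=ak$, with $k\in K_m$ and $a$ diagonal and satisfying \eqref{dom}.
Suppose that $x(h)\ge-\Lambda$ and $y(h)\le\Lambda-C$, where $C\ge C_1+ml$.
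Let $\phi_h$ be the function supported on $U_mhK_m(l)$ with $\phi_h(uhk')=\psi(u)$.
It suffices to show that $\phi_h\in\alpha(V_N)$.

The vector $\pi(h^{-1})W_1$ is fixed by the lower right block of $J^-$.
Since the entries of $h^{-1}$ lie in $\pp^{C_1-\Lambda}$, it is also fixed by the root subgroups of $J^-$ in the positions $(n,1),\dots,(n,m)$.
Hence its average over $J^-$ is its average over $\bar n(\LL)$.
The value of this average at $h'\in H$ is
\[
 \int_\LL W_1(h'h^{-1}\bar n(ch^{-1}))\,dc=W_1(h'h^{-1})\vol\{c\in\LL\mid ch^{-1}\equiv0\bmod\pp^{ml}\}.
\]
By \eqref{dom}, $a^{-1}ba\in K_m(l)$ for every lower triangular $b\in K_m(ml)$.
So $h'\mapsto W_1(h'h^{-1})$ is the product of $\phi_h$ with the characteristic function of a nonempty open subset of its support.
Averaging over $K_m(l)$ therefore gives a positive multiple of $\phi_h$.
Finally, averaging against $\chi^{-1}$ over $J\cap U'$ produces an element of $V_N$.
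This last step multiplies the restriction to $H$ by the characteristic function of $\{x\ge-\Lambda\}$.
Hence $\phi_h\in\alpha(V_N)$.
The assertion on $\alpha'$ follows by applying this to $\pi^\vee$.

(2) The dimension is constant along a tempered family, so we may fix $\pi$.
For $\sigma$ with cuspidal support $(\rho_i)$, put
\[
 z_1(\sigma)=\omega_\sigma(-1)^{n-1}\prod_i\frac{\varepsilon(1/2,\pi,\rho_i)}{L(1/2,\pi,\rho_i)},\qquad z_2(\sigma)=\prod_i\frac1{L(1/2,\pi^\vee,\rho_i^\vee)}.
\]
These are regular functions of the cuspidal support, hence elements of the Bernstein centre \cite{bd}.
So there are $K_m(l)$-biinvariant $b_1,b_2\in C_c^\infty(H)$ such that
\[
 Z(s,R(b_i)\phi,W')=z_i(\sigma\nu^{s-1/2})Z(s,\phi,W')
\]
for $K_m(l)$-invariant $\phi$.

Let $W\in V_N^{K_m(l)}$.
By Lemma \ref{lemalpha} (3) and the multiplicativity of $\gamma$-factors, $R(b_1)\alpha W$ and $R(b_2)\alpha'W$ have the same zeta integrals.
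These are Laurent polynomials in $q^{-s}$, because $L(s,\pi,\sigma)^{-1}$ divides $\prod_iL(s,\pi,\rho_i)^{-1}$ \cite[Theorem 3.1]{jpss2}.
We may therefore compare coefficients.
On each $G_m^j$, both functions have compact support modulo $U_m$.
Such a function is determined by its integrals against all $W'$ \cite[\S3]{jpss1}.
Thus $R(b_1)\alpha W=R(b_2)\alpha'W$.

This function is supported in $\{x\ge-\Lambda-C',\ y\le\Lambda+C'\}$, with $C'$ depending only on $b_1,b_2$.
By \eqref{dom}, it lies in a space of dimension $O(N^m)$.
If it is zero, then all $Z(s,\alpha W,W')$ vanish, since $z_1(\sigma\nu^s)$ is never identically zero in $s$.
Then $\alpha W=0$, and so $W=0$.
\end{proof}

\subsection{The spectral side}
Fix a discrete series $\delta$ of $H$.
The representation $\HH$ is tempered, since $U_m$ is amenable.
So the Harish-Chandra Schwartz algebra of $H$ acts on it, continuously for the operator norm.
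\begin{lemma}\label{lemf}
There are a Schwartz function $f$ on $H$, supported in $G_m^0$, and a $\psi$-Whittaker function $W_\delta$ of $\delta$ with the following properties.
\begin{enumerate}
\item[(1)] The restrictions $e_j$ of $W_\delta$ to $G_m^j$, for $j\in\Z$, are orthonormal in $\HH$. The operator $R(f)$ is the orthogonal projection onto their closed span $\mathcal K$.
\item[(2)] For every bounded measurable class function $\Phi$,
\[
 \int_Hf\,|D|^{-1/2}\Phi\,dh=\int_{\EE_m^0}\Phi\,\Phi_{\delta^\vee}\,dP.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The restriction of $\delta$ to $G_m^0$ is a sum $\delta_1\oplus\dots\oplus\delta_t$ of inequivalent square-integrable representations.
Here $t$ is the number of unramified characters which fix $\delta$.
Choose unit vectors $\mathbf v_i\in\delta_i$.
Put $f(h)=\sum_id_i\overline{\langle\delta(h)\mathbf v_i,\mathbf v_i\rangle}$ on $G_m^0$, where $d_i$ is the formal degree of $\delta_i$.
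On a tempered representation of $G_m^0$, the function $f$ projects onto the closed span of the images of the $\mathbf v_i$ under intertwining operators.

Let $\HH_j\subset\HH$ be the space of functions supported in $G_m^j$.
By uniqueness of Whittaker functionals, $\operatorname{Hom}_{G_m^0}(\delta,\HH_j)$ is spanned by the map $\iota_j$ which restricts Whittaker functions to $G_m^j$.
Hence $\iota_j$ is nonzero on exactly one $\delta_i$, where it is a multiple of an isometry.
Translation by $H$ shows that its norm does not depend on $j$.
We normalize this norm to be $1$, and let $W_\delta$ correspond to $\sum\mathbf v_i$.
This gives (1).

By results of Harish-Chandra (see \cite{clo2}), $f|D|^{-1/2}$ is integrable, and the regular orbital integrals of $f$ vanish off the elliptic set.
On the elliptic elements of $G_m^0$ they are proportional to $\overline{\Theta_\delta}$.
The Weyl integration formula now gives (2) up to a constant.
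For $\Phi=\Phi_\delta$, both sides are equal to $t$, by \eqref{orth}.
\end{proof}

Fix $l\ge1$ such that $K_m(l)$ fixes all the $\mathbf v_i$.
\begin{proposition}\label{propspec}
There are numbers $C_N$, independent of $\pi$, such that
\[
 \lim_{N\to\infty}\bigl(\tr(R(f)E_N)-C_N\bigr)=-a(\pi,\delta^\vee).
\]
The sequence is bounded uniformly for $\pi\in\TT$.
\end{proposition}
\begin{proof}
Put $z=q^{1/2-s}$, and identify $\mathcal K$ with $L^2$ of the unit circle by $e_j\mapsto z^j$.
We have
\[
 Z(s,\phi,\overline{W_\delta})=\sum_j\langle\phi,e_j\rangle z^j.
\]
Since $\pi$ and $\delta$ are tempered, $L(s,\pi,\delta^\vee)^{-1}=\prod_i(1-\beta_iz)$ with $|\beta_i|\le q^{-1/2}$, and
\[
 \omega_\delta(-1)^{n-1}\gamma(s,\pi,\delta^\vee)=\zeta z^{a}\prod_i\frac{1-\beta_iz}{1-\bar\beta_iz^{-1}}=:\sum_{k\in\Z}\gamma_kz^k,
\]
where $|\zeta|=1$ and $a=a(\pi,\delta^\vee)$.
On the circle, this function has modulus $1$ and winding number $a$.
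The $\gamma_k$ decay exponentially, uniformly in $\pi$.
Let $\Gamma$ be the unitary operator of multiplication by it.
The series for $\alpha W$ and $\alpha'W$ converge on the circle, so Lemma \ref{lemalpha} (3) gives $R(f)\alpha'=\Gamma R(f)\alpha$ on $V_N$.

Let $T$ and $T'$ be the compressions to $\mathcal K$ of the orthogonal projections onto $\alpha(V_N)$ and $\alpha'(V_N)$.
Then $T'=\varrho^{-2}\Gamma T\Gamma^{-1}$.
By Lemma \ref{lemsize} (1), both $T$ and $T'$ tend strongly to $1$ as $N\to\infty$.
Hence $\varrho=1$.
Let $\Pi$ be the projection onto the closed span of the $e_j$ with $j\le0$.
Then
\begin{equation}\label{split}
 \tr(R(f)E_N)=\tr T=\tr(T\Pi)+\tr(T'(1-\Pi))+\tr\bigl(T(\Gamma^{-1}\Pi\Gamma-\Pi)\bigr).
\end{equation}

The operator $\Gamma^{-1}\Pi\Gamma-\Pi=\Gamma^{-1}[\Pi,\Gamma]$ has trace norm at most $\sum|k\gamma_k|$.
Summing its diagonal entries, as in the index formula for Toeplitz operators, we find that its trace is $-\sum k|\gamma_k|^2=-a$.
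So the last term of \eqref{split} is uniformly bounded and tends to $-a$.

The first term is $\sum_{j\le0}\|E_Ne_j\|^2$.
Let
\[
 \Omega=\{h\in U_m\backslash H\mid v(\det h)\le0,\ x(h)\ge-\Lambda\}.
\]
By Lemmas \ref{lemalpha} (1) and \ref{lemsize} (1), the first term lies between the integrals of $|W_\delta|^2$ over $\Omega\cap\{y\le\Lambda-C\}$ and over $\Omega$.
By \eqref{dom}, on the support of $W_\delta$ in $\Omega$ the valuation $v(\det h)$ takes only $O(N)$ values, and $x\le ml$.
So $y-x\ge\Lambda-C-ml$ on the part omitted in the lower bound.
Whittaker functions of discrete series decay exponentially \cite{lm}: for some $\epsilon>0$, the integral of $|e_j|^2$ over $\{y-x\ge k\}$ is $O(q^{-\epsilon k})$, uniformly in $j$.
Therefore
\[
 \tr(T\Pi)=\int_\Omega|W_\delta|^2+O(Nq^{-\epsilon N}).
\]
The main term does not depend on $\pi$.
The second term of \eqref{split} is treated in the same way, with the region $\{v(\det h)>0,\ y\le\Lambda\}$.
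Let $C_N$ be the sum of the two main terms.
\end{proof}

\subsection{The geometric side}
For $\Psi\in Q_n$, let $\Theta_\Psi$ be the class function $|D|^{-1/2}\Psi$, extended by zero to all of $G_n$.
We claim that if $c_0(\Psi)=0$, then for every $\beta>0$,
\begin{equation}\label{trace}
 -A(\Psi,\Phi_{\delta^\vee})=\lim_{N\to\infty}\int_{\|h\|\le q^{\beta N}}f(h)\,\kappa(h)^{-1}\,\Theta_\Psi^{(N)}(h)\,dh.
\end{equation}
Indeed, let $f_N$ be the restriction of $f$ to $\{\|h\|\le q^{\beta N}\}$.
Since $f$ is a Schwartz function, $\|R(f-f_N)\|=O(N^{-k})$ for every $k$.
By Lemma \ref{lemsize} (2), Proposition \ref{propspec} therefore remains true with $f_N$ in place of $f$.
Integrate it against the measure $\mu$ attached to $\Psi$ in Lemma \ref{lemwave}.
The constants $C_N$ disappear because $\int d\mu=0$.
Now \eqref{trace} follows from Lemma \ref{lemalpha} (2) and dominated convergence.

In the next proposition we also allow $m=n$.
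\begin{proposition}\label{key}
Let $\Phi\in Q_n^\circ$, and let $\delta$ be a discrete series of $G_m$ with $m\le n$. Then
\[
 A(\Phi,\Phi_{\delta^\vee})=\begin{cases}0,&m<n,\\[2pt] \displaystyle-\int_{\EE_n^0}\frac{\Phi(P)\Phi_{\delta^\vee}(P)}{|P(1)|}\,dP,&m=n.\end{cases}
\]
\end{proposition}
\begin{proof}
Choose $\eta>0$ such that $\Phi$ vanishes on $\{|P(1)|<\eta\}$.
Note that $c_0(\Phi)=0$.

Suppose that $m<n$, and apply \eqref{trace} with $\Psi=\Phi$ and $\beta=1/m$.
Every element of $hJ$ is conjugate to some $g\in hJ^0$.
The last row of $1-g$ lies in $\pp^{2N}$, its first $m$ rows are bounded by $q^{N/m}$, and the other rows are integral.
Hence $|\det(1-g)|\le q^{-N}$.
So the integrand in \eqref{trace} vanishes for large $N$.

Suppose that $m=n$.
Put $\Psi=\Phi*\one_1\in Q_{m+1}$.
Then $c_0(\Psi)=0$ and $A(\Psi,\cdot)=A(\Phi,\cdot)$.
We apply \eqref{trace} on $G_{m+1}$, where $r=0$, $\kappa=1$ and $\chi=1$.
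By Lemma \ref{lemf} (2), it suffices to show that
\begin{equation}\label{desc}
 \int_{hK_m(l)}\Theta_\Psi^{(N)}(h')\,dh'=\int_{hK_m(l)}\frac{\Theta_\Phi(a)}{|P_a(1)|}\,da
\end{equation}
for $N$ large and $\|h\|\le q^{\beta N}$, where $\beta$ is small in terms of $m$.

The set $hK_m(l)J$ consists of the matrices
\[
 g=\begin{pmatrix}a&b\\c&t\end{pmatrix},\qquad a\in hK_m(l),\quad b\in h(\pp^N)^m,\quad c\in(\pp^N)^m,\quad t\in1+\pp^{2N},
\]
and its Haar measure is the product measure.
We fix $b,c,t$ and integrate over $a$.
Call a quantity \emph{small} if it is $O(q^{-2N}\|h\|^k)$, with $k$ depending only on $m$.
We choose $\beta$ so that the finitely many small quantities below are $O(q^{-3N/2})$.
In particular, the coefficients of $P_g-(X-1)P_a$ are small.

We have $\Psi(P_g)=\sum_\tau\Phi(P_g/(X-\tau))$, where $\tau$ runs over the roots of $P_g$ in $\OO^\times$.
Suppose that the term for $\tau$ is nonzero, and put $S=P_g/(X-\tau)$.
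Then $S\in\PP_m$ and $|S(1)|\ge\eta$.
Since $P_g(1)=(1-\tau)S(1)$ is small, so is $1-\tau$.
From $P_g'(1)=S(1)+(1-\tau)S'(1)$ we then get $|P_a(1)|=|S(1)|\ge\eta$.
Thus only the set $\{a\in hK_m(l)\mid|P_a(1)|\ge\eta\}$ contributes to either side of \eqref{desc}.
This set is a union of balls of radius $q^{-N}$ in the space of matrices.

Let $a$ lie in such a ball.
On the disc $|\tau-1|\le q^{-N}$, the entries of $(\tau-a)^{-1}$ are bounded by $\eta^{-1}\|h\|^m$.
So $\tau\mapsto t+c(\tau-a)^{-1}b$ is a contraction of the disc.
Its fixed point $\tau=\tau(a)$ is the only root of $P_g$ in the disc.
Put $\mathbf y=c(\tau-a)^{-1}$ and $a'=a-b\mathbf y$.
Then
\[
 \begin{pmatrix}1&0\\\mathbf y&1\end{pmatrix}g\begin{pmatrix}1&0\\-\mathbf y&1\end{pmatrix}=\begin{pmatrix}a'&b\\0&\tau\end{pmatrix},
 \qquad\text{so}\qquad
 \Theta_\Psi(g)=\frac{\Theta_\Phi(a')}{|P_{a'}(\tau)|}=\frac{\Theta_\Phi(a')}{|P_{a'}(1)|}.
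\]
The map $a\mapsto b\mathbf y$ has small values and a small Lipschitz constant.
Hence $a\mapsto a'$ is an isometry of the ball onto itself, and so it preserves the measure.
This proves \eqref{desc}.
\end{proof}

\section{Proofs of the main results}\label{secproof}
We now combine Lemma \ref{lemring} and Proposition \ref{key} with a calculation for the trivial representations.

\subsection{Trivial representations}
\begin{lemma}\label{lemtriv}
Let $n\ge1$, and let $\delta$ be a discrete series of $G_m$ with $m<n$.
Then $A$ and $B$ agree at $(\Phi_\delta,\one_n)$. They also agree at $(\one_n,\one_n)$.
\end{lemma}
\begin{proof}
Both forms vanish at $(\one_1,\one_1)$, so let $n\ge2$.
Write $S_l=\Phi_{\St_l}\in Q_l$ and $S_0=\one_0=1$.
The Steinberg character is an alternating sum of induced characters.
In $Q[[Y]]$ this says that
\[
 \Bigl(\sum_n\one_nY^n\Bigr)*\Bigl(\sum_lS_l(-Y)^l\Bigr)=1.
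\]
Since $c_0(S_l)=1$, every derivation $\partial$ satisfies
\[
 \sum_n\partial(\one_n)Y^n=-(1+Y)^2\sum_l\partial(S_l)(-Y)^l.
\]
Comparing coefficients, we get
\begin{equation}\label{second}
 \partial(\one_n)=(-1)^{n-1}\bigl(\partial S_n-2\partial S_{n-1}+\partial S_{n-2}\bigr).
\end{equation}
By \cite[Theorems 3.1 and 8.2]{jpss2}, $a(\St_k(\rho),\St_l)$ is $kl-\min(k,l)$ if $\rho$ is an unramified character, and is $kl\,a(\rho)$ otherwise.
Hence, for a discrete series $\delta$ of any degree,
\begin{equation}\label{Atriv}
 A(\Phi_\delta,\one_n)=\begin{cases}(-1)^{n-1},&\delta\sim\St_{n-1},\\0,&\text{otherwise.}\end{cases}
\end{equation}
Applying \eqref{second} to $\partial=A(\cdot,\one_n)$, we get $A(\one_n,\one_n)=-2$.

By \eqref{gen}, $B(\Phi_\delta,\one_n)$ is zero if $m<n-1$, and is $-\int_{\EE_{n-1}^0}\Phi_\delta\one_{n-1}\,dP$ if $m=n-1$.
On $\EE_{n-1}^0$ we have $\one_{n-1}=(-1)^nS_{n-1}$.
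So \eqref{orth} shows that this value agrees with \eqref{Atriv}.
Finally, put $\theta=(q-1)q^{n-1}/((q^n-1)(q^{n-1}-1))$.
By \eqref{gen} and \eqref{vol},
\[
 B(\one_n,\one_n)=-\int_{\EE_{n-1}^0}|D|\,|P(1)|\,dP-\int_{\EE_n^0}\frac{|D|}{|P(1)|}\,dP=-(1-\theta)-(1+\theta)=-2.\qedhere
\]
\end{proof}

\subsection{Conductors}
\begin{proof}[Proof of Theorem \ref{main}]
We show that $\Delta=A-B$ vanishes on $Q_n\times Q_m$, by induction on $n+m$.
By symmetry we may assume that $n\ge m\ge1$.
Since $\Delta$ is a derivation in each variable, the induction hypothesis shows that it vanishes on $I_n\times Q_m$ and on $Q_n\times I_m$.
By Lemma \ref{lemring} (3), $Q_m/I_m$ is spanned by discrete series characters.

For $\Phi\in Q_n^\circ$, we have $c_\Phi(1)=0$, and $c_\Phi$ vanishes in degrees less than $n$.
So Proposition \ref{key} says that $\Delta(Q_n^\circ,Q_m)=0$.
By Lemma \ref{lemring} (2), it remains to show that $\Delta(\one_n,Q_m)=0$.
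If $m<n$, this is Lemma \ref{lemtriv}.
If $m=n$, then symmetry and Lemma \ref{lemring} (2) reduce us to $\Delta(\one_n,\one_n)=0$, which is again Lemma \ref{lemtriv}.
\end{proof}

\begin{remark}
The terms with $k\ge2$ cannot be omitted, and the individual terms need not be integers.
Let $\pi$ be a supercuspidal representation of $G_2$ of depth zero, so that $c_\pi(u)=2-2|1-u|$.
Then Theorem \ref{main} reads
\[
 a(\pi,\pi^\vee)=\Bigl(4+\frac{4q}{q^2-1}\Bigr)-\Bigl(2+\frac{4q}{q^2-1}\Bigr)=2.
\]
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\Psi=\Phi_\pi-\Phi_{\pi'}$, so that $c_\Psi(1)=0$.
The ``if'' part of (1) is immediate from Theorem \ref{main}.
Conversely, suppose that the conductors agree, and that $c_\Psi$ vanishes in degrees less than $k$, where $k\le m$.
By Theorem \ref{main}, the integrable class function $c_\Psi(P)|D(P)|^{-1/2}|P(1)|^{-1}$ on $\OO_{\DD_k}^\times$ is orthogonal to all irreducible characters of $\DD_k^\times$.
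So it vanishes almost everywhere.
By continuity, $c_\Psi=0$ on $\EE_k^0$.
This proves (1) by induction on $k$.

The left hand side of (2) is
\[
 -A(\Psi,\overline\Psi)=\sum_{k=1}^n\int_{\EE_k^0}\frac{|c_\Psi(P)|^2}{|P(1)|}\,dP,
\]
and the right hand side is the term $k=n$.
\end{proof}

\subsection{$L$-factors and $\gamma$-factors}
\begin{proof}[Proof of Theorem \ref{gamma}]
Both sides of the first formula are additive in the discrete series factors of $\pi$ and $\pi'$.
Both are compatible with unramified twists.
So we may assume that $\pi=\St_l(\rho)$ and $\pi'=\St_{l'}(\rho')$.

Let $P\in\EE_k^j$ with $j>0$.
The Jacquet module of $\pi$ of type $(k,n-k)$ vanishes unless $k=i\deg\rho$ for some $i\le l$.
In that case it is $\St_i(\rho)\nu^{(l-i)/2}\otimes\St_{l-i}(\rho)\nu^{-i/2}$.
The theorems of Casselman and Rodier then give
\[
 c_\pi(P)=q^{-j(l-i)/2}\,\Phi_{\St_i(\rho)}(P).
\]
By \eqref{orth},
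\[
 \sum_k\int_{\EE_k^j}c_\pi c_{\pi'}\,dP=\sum_{i=1}^{\min(l,l')}\ \sum_{z:\ \rho'\cong\rho^\vee\otimes z^{v\circ\det}}\bigl(zq^{\,i-(l+l')/2}\bigr)^j.
\]
By \cite[Proposition 8.1 and Theorem 8.2]{jpss2}, $L(s,\pi,\pi')$ is the product of $(1-zq^{\,i-(l+l')/2-s})^{-1}$ over the same pairs $(i,z)$.
This proves the first formula.

Now take the logarithmic derivative of
\[
 \gamma(s,\pi,\pi')=\varepsilon(s,\pi,\pi')\,\frac{L(1-s,\pi^\vee,\pi'^\vee)}{L(s,\pi,\pi')}.
\]
By Theorem \ref{main}, the $\varepsilon$-factor gives the integrals over the $\EE_k^0$.
The denominator gives those over the $\EE_k^j$ with $j>0$, where $|P(1)|=1$.
Passing to the contragredient inverts the roots of $P$.
So the numerator gives the integrals with $j<0$, where $|P(1)|=|P(0)|$.
\end{proof}

\section{The metaplectic group of rank 1}\label{secmp}
We return to the metaplectic cover $\widetilde G$ of $\SL_2(F)$, with no restriction on $p$.
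Fix a nontrivial additive character $\psi'$.
For an irreducible tempered representation $\pi$ of $\PGL_2(F)$, let $\Pi(\pi)$ be its Waldspurger packet.
It consists of the genuine irreducible representations of $\widetilde G$ whose $\psi'$-theta lift is $\pi$ or the Jacquet--Langlands transfer of $\pi$.
Put
\[
 \widetilde\Phi_\pi=|D|^{1/2}\sum_{\tilde\pi\in\Pi(\pi)}\Theta_{\tilde\pi}.
\]

We use the character identity of Schultz \cite{sch}, which is the case $n=1$, $s=1$ of the main theorem of Luo \cite{luo}.
Let $g\in G_2$ have eigenvalues $x_1,x_2$, and let $\tilde g\in\widetilde G$ be regular with eigenvalues $(x_1/x_2)^{\pm1}$.
The identity says that $\widetilde\Phi_\pi(\tilde g)$ is the product of $\Phi_\pi(g)$ and a root of unity independent of $\pi$.
Since $\Phi_{\pi'}$ is real for a tempered representation $\pi'$ of $\PGL_2(F)$, we get
\[
 \widetilde\Phi_\pi(\tilde g)\overline{\widetilde\Phi_{\pi'}(\tilde g)}=\Phi_\pi(g)\Phi_{\pi'}(g).
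\]
So the left hand side depends only on the eigenvalue $x_1/x_2$ of $\tilde g$.
We denote it by $S_{\pi,\pi'}(x_1/x_2)$.
Theorem \ref{main} now takes the following form.
\begin{corollary}
For irreducible tempered representations $\pi,\pi'$ of $\PGL_2(F)$, we have
\[
 a(\pi,\pi')=\int_{\OO^\times}\frac{4-S_{\pi,\pi'}(u)}{|1-u|}\,du-\int_{\EE_2^0}\frac{S_{\pi,\pi'}(x_1/x_2)}{|P(1)|}\,dP,
\]
where $x_1,x_2$ are the roots of $P$. In particular,
\[
 a(\pi)=\frac12\int_{\OO^\times}\frac{4-S_{\pi,1\times1}(u)}{|1-u|}\,du.
\]
\end{corollary}
\begin{remark}
Suppose that $p$ is odd and that $\psi'$ has conductor $-\epsilon$, with $\epsilon\in\{0,1\}$.
Let $\tilde\pi\in\Pi(\pi)$ be $\psi'$-generic, and suppose that its newform level $c_1^\epsilon(\tilde\pi)$, in the sense of \cite{ish}, is finite.
By \cite[Theorem 1.4]{ish}, this level is $a(\pi)$.
It is therefore given by the last integral, in one formula for principal series, Steinberg and supercuspidal representations.
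\end{remark}

\end{document}
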